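\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\def\ZZ{{\mathbb Z}}\def\RR{{\mathbb R}}\def\EE{{\mathbb E}}
\def\cZ{{\mathcal Z}}\def\cR{{\mathcal R}}\def\cL{{\mathcal L}}
\def\cE{{\mathcal E}}\def\cS{{\mathcal S}}\def\cB{{\mathcal B}}
\def\xx{{\bf x}}\def\yy{{\bf y}}
\def\ba{{\boldsymbol\alpha}}\def\bd{{\boldsymbol\delta}}
\def\La{\Lambda}\def\la{\lambda}\def\ka{\kappa}\def\eps{\varepsilon}
\def\be{\begin{equation}}\def\ee{\end{equation}}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{The central charge and the torus partition function of non solvable
Ashkin--Teller and eight-vertex models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study two planar Ising models coupled by a weak, even, finite range
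interaction with the symmetries of the square lattice. This class contains the
Ashkin--Teller and eight-vertex models near the decoupling point, together with
their non solvable perturbations, and its critical exponents vary with the
coupling. We prove that the central charge, defined by the finite size
correction to the critical pressure, is exactly $1$. This answers a question of
Giuliani and Mastropietro. More precisely, we show that the critical torus
partition function, divided by its bulk factor, converges to the modular
invariant partition function of the $c=1$ orbifold, whose radius is fixed by the
scaling dimension of the energy. The proof compares an analytic renormalization
group map, order by order, with an exactly solvable model on the torus.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

Conformal Field Theory (CFT) predicts how the partition function of a critical
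planar lattice model depends on the shape of the box. On a long cylinder of
circumference $\ell$, the pressure should exceed its bulk value by
$\pi c/6\ell^2$, where $c$ is the central charge \cite{A,BCN}. On a torus, the
factor left after removing the bulk term should converge to a modular invariant
function, whose expansion lists all the scaling dimensions of the theory
\cite{C}. For free fermion models both statements follow from the exact solution
\cite{FF,KSW}, but they are expected to hold whether or not the model is solvable.

Giuliani and Mastropietro \cite{GM} proved the cylinder formula, with $c=1/2$,
for weak ferromagnetic perturbations of the Ising model. Such perturbations are
irrelevant, so that the finite size correction is that of the free fixed point.
They left open the case $c=1$, which includes the Ashkin--Teller and eight-vertex
models. There the interaction is marginal: it does not decay under
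renormalization, and it changes the critical exponents \cite{M04,GM05,BFM}.
Convergent expansions then give only $c=1+O(\la)$, and an exact cancellation has
to be found. Later work on scaling limits has dealt with correlations of a single
perturbed layer \cite{CGG,O1}, and with the height functions and clusters of the
solvable six-vertex and Ashkin--Teller models \cite{DKLM,O2}. To our knowledge,
neither prediction has been proved for a non solvable Ashkin--Teller or
eight-vertex model. Here we prove both.

We consider two layers of spins $\pm1$, one on $\ZZ^2$ and one on $\ZZ^2+\bd$,
where $\bd$ is $(0,0)$ or $(\frac12,\frac12)$. If $b$ is a nearest neighbor bond
of either layer, $s_b$ is the product of its two spins. For a finite set $B$ of
bonds, $s_B=\prod_{b\in B}s_b$. On the torus $\La=\La_{\ell,L}$, with even sides
$\ell$ and $L$, the partition function is
\be\label{model}
Z(\La)=\sum_{\rm spins}\exp\Big\{\beta\sum_b s_b+\la\sum_B v_B\,s_B\Big\}.
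\ee
The coefficients $v_B$ are real, of either sign, and vanish when the diameter of
$B$ exceeds a fixed range. They are invariant under the translations, rotations
and reflections of $\ZZ^2$, and under the exchange of the layers (combined with
the translation by $\bd$). Every finite range interaction that has these
symmetries and is even in each layer can be written in this way. The
Ashkin--Teller model has $\bd=0$ and $v_B=1$ on pairs of superposed bonds. The
eight-vertex model, in its spin representation, has $\bd\ne0$ and $v_B=1$ on
pairs of crossing bonds.

For $\rho>0$ let $q=e^{-2\pi\rho}$ and $\eta=q^{1/24}\prod_{n\ge1}(1-q^n)$. Let
$\theta_2=\sum_{n\in\ZZ+1/2}q^{n^2/2}$, $\theta_3=\sum_{n\in\ZZ}q^{n^2/2}$ and
$\theta_4=\sum_{n\in\ZZ}(-1)^nq^{n^2/2}$. The partition function of the $c=1$
orbifold, proposed for the Ashkin--Teller model in \cite{Y,S}, is
\be\label{orb}
Z_{\rm orb}(x,\rho)=\frac1{2\eta^2}\sum_{m,n\in\ZZ}q^{\,xm^2/4+n^2/x}
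+\frac\eta{\theta_2}+\frac\eta{\theta_3}+\frac\eta{\theta_4}.
\ee

\begin{theorem}\label{thm}
For every interaction $v$ as above there are $\la_0>0$ and real analytic
functions $\beta_c,f_\infty,u,x$ of $\la\in(-\la_0,\la_0)$, with
$\tanh\beta_c(0)=\sqrt2-1$ and $x(0)=1$, such that the following holds at
$\beta=\beta_c(\la)$.
\begin{enumerate}
\item[(i)] As $\ell\to\infty$,
\be\label{cyl}
\lim_{L\to\infty}\frac{\log Z(\La_{\ell,L})}{\ell L}
=f_\infty+\frac{\pi c}{6\ell^2}+o(\ell^{-2}),\qquad c=1 .
\ee
\item[(ii)] If $\ell\to\infty$ and $L/\ell\to\rho\in(0,\infty)$, then
\be\label{tor}
e^{-f_\infty\ell L}\,Z(\La_{\ell,L})\longrightarrow Z_{\rm orb}(x(\la),\rho).
\ee
\item[(iii)] The number $x(\la)$ is the scaling dimension of the energy: there
are $c_1,c_2>0$ such that, for large $\ell$,
\be\label{ene}
c_1\ell^{-x(\la)}\le\ell^{-2}\,\partial_\beta\log Z(\La_{\ell,\ell})-u
\le c_2\ell^{-x(\la)} .
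\ee
\end{enumerate}
\end{theorem}

Item (i) is the conjecture stated in \cite{GM}. Items (ii) and (iii) say that a
single critical exponent determines the whole finite size behavior. Expanding
\eqref{orb} as $\sum_\Delta q^{\Delta-1/12}$ gives the predicted operator
content, including the dimensions $1/8$ (twice), $x/4$, $x$ and $1/x$ attributed
to the spins, the polarization, the energy and the crossover field. The exponent
does depend on $\la$. For the two models named above we find
$x=1-4\la/\pi+O(\la^2)$, in agreement with \cite{KW}. The theorem is restricted
to weak coupling and rectangular tori, and we give no rate of convergence.

The proof has three parts.
\begin{enumerate}
\item We write $Z(\La)$ as a sum of sixteen Grassmann integrals and treat all of
them, zero modes included, with one analytic renormalization group (RG) map. The
finite volume map acts on the same space of kernels as the infinite volume one,
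so the two can be subtracted. As a result, trajectories that converge to the same
fixed point have the same finite size corrections.
\item These corrections are analytic in the coupling, so it suffices to find
their Taylor coefficients. We do this with a Thirring model with a smooth
interaction, which can be solved on the torus as a formal power series. No
convergence is required of this model.
\item The same solution shows that the fixed points exist. A term of order $k$ in
the beta function would make the $k$-th coefficient of the doubly periodic
partition function grow like $\log\ell$, and the exact formula rules this out.
\end{enumerate}
The Grassmann representation comes from \cite{M04,GGM}, the bounds on fermionic
expansions from \cite{GK,Le,AR}, and the Banach space setting is close to
\cite{GMR}. The idea of deducing the vanishing of the beta function from a
solvable model, there the Luttinger model \cite{ML}, is due to \cite{BGM,BGPS}.
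A proof by Ward identities is in \cite{BM05}, and a smooth Thirring model serves
as a reference in \cite{BFM}. Our solution of that model adapts the loop
cancellation of \cite{DL} and the formal torus computation of \cite{FP}.

Section \ref{sec2} recalls the case $\la=0$. Section \ref{sec3} proves the
theorem, using the solution of the reference model, which is derived in Section
\ref{sec4}. The estimates on a single integration step are in the Appendix.

\section{The decoupled layers}\label{sec2}

We collect what we need from the exact solution; see \cite[Sec.~2]{GM} and
\cite[Sec.~II]{GGM}. Consider one layer, and put $t=\tanh\beta$,
$t_0=\sqrt2-1=\tanh\beta_0$ and $|\La|=\ell L$. Each site carries Grassmann
variables $\xi_{\xx,k}$, $k=0,\dots,3$, which are $\bar H,-\bar V,H,-V$ in the
notation of \cite{GM}. We set $\xi_{\xx,k+4}=-\xi_{\xx,k}$. Let
$E_b=\xi_{\xx,0}\xi_{\xx+{\bf e}_1,2}$ for a horizontal bond,
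$E_b=\xi_{\xx,1}\xi_{\xx+{\bf e}_2,3}$ for a vertical one, and
\[
S_t=t\sum_bE_b+\sum_\xx\sum_{0\le k<l\le3}\xi_{\xx,k}\xi_{\xx,l}.
\]
The label $\alpha=(\alpha_1,\alpha_2)\in\{\pm\}^2$ specifies periodic or
antiperiodic conditions for $\xi$, and $\La^*_\alpha$ is the corresponding set of
momenta. Let $\varsigma_{++}=-1$, and $\varsigma_\alpha=1$ otherwise.
Differentiating the Grassmann formula for $Z$ with respect to the couplings of
the bonds in $B$ gives
\be\label{grass}
\sum_{\rm spins}e^{\beta\sum_bs_b}s_B=\frac{(2\cosh^2\beta)^{|\La|}}2
\sum_\alpha\varsigma_\alpha\int_\alpha D\xi\;e^{S_t}
\prod_{b\in B}\big(t+(1-t^2)E_b\big).
\ee
Making the spins antiperiodic in direction $2$ reverses $\alpha_2$ in the
integral and leaves $\varsigma_\alpha$ unchanged. Moreover
\be\label{free}
\int_\alpha D\xi\,e^{S_t}=\prod_{p\in\La_\alpha^*}
\big[(1-2t-t^2)^2+t(1-t^2)\Omega(p)\big]^{1/2},\qquad
\Omega(p)=4-2\cos p_1-2\cos p_2,
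\ee
where the factor with $p=0$ is read as $1-2t-t^2$.

\medskip\noindent{\it Critical modes.}
Identify the plane with $\mathbb C$. The rotation
$\xi_{\xx,k}\to\xi_{i\xx,k+1}$ and the reflection
$\xi_{\xx,k}\to i\xi_{\bar\xx,-k}$ leave $S_t$ invariant, and they permute the
$E_b$ as they permute the bonds. Write
\[
\xi_k=(2t_0)^{-1/2}\big(e^{-i\pi(3k-1)/4}\psi_++e^{i\pi(3k-1)/4}\psi_-\big)
+\text{components along }e^{\pm i\pi k/4}.
\]
At $t=t_0$ and $p=0$, the last two components have a nondegenerate action and
decouple from $\psi$. Eliminating them for small $p$ leaves the weight
$e^{-\frac12(\psi,D_{\rm lat}\psi)}$, where $D_{\rm lat}$ is smooth and
\be\label{D}
D_{\rm lat}(p)=D(p)+O(p^2),\qquad D(p)={\rm diag}(ip_+,ip_-),\qquad
p_\pm=p_1\pm ip_2 .
\ee
On constant $\psi$, each $E_b$ equals $-\cE/t_0$, where $\cE=i\psi_+\psi_-$. The
rotation and the reflection become
\be\label{sym}
\psi_\pm(\xx)\to-e^{\pm i\pi/4}\psi_\pm(i\xx),\qquad
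\psi_\pm(\xx)\to\pm\psi_\mp(\bar\xx).
\ee
Complex conjugation becomes the antilinear map $\psi_+\leftrightarrow\psi_-$.

For $\alpha=(++)$ the constant mode of $\psi$ does not appear in $S_{t_0}$. We
write it as $|\La|^{-1/4}\vartheta_\pm$, with
$\int d\vartheta\,i\vartheta_+\vartheta_-=1$. In all four cases
$\int_\alpha D\xi\,e^{S_{t_0}}(\cdot)=N_\alpha\int d\vartheta\,\EE(\cdot)$, where
$\EE$ is the normalized Gaussian expectation over the other modes, and
$\int d\vartheta$ is absent if $\alpha\ne(++)$. From \eqref{free}, differentiated
in $t$ when $\alpha=(++)$, we get
\[
N_\alpha=(2t_0^2)^{|\La|/2}\prod_{p\in\La^*_\alpha}\Omega(p)^{1/2}\quad
(\alpha\ne(++)),\qquad
N_{++}=(2t_0^2)^{|\La|/2}|\La|^{-1/2}\prod_{p\ne0}\Omega(p)^{1/2}.
\]

\noindent{\it Asymptotics.}
Let $\ZZ_\alpha=\ZZ+(1+\alpha_1)/4$ and
\[
\theta_\alpha(w)=\sum_{n\in\ZZ_\alpha}(-\alpha_2)^{\lfloor n\rfloor}
q^{n^2/2}e^{inw},\qquad\theta_\alpha=\theta_\alpha(0).
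\]
Thus $\theta_{--},\theta_{-+},\theta_{+-}$ are $\theta_3,\theta_4,\theta_2$, and
$\theta_{++}'(0)=i\eta^3$. There is a constant $f_0$ such that, as
$\ell\to\infty$ with $L/\ell\to\rho$ \cite{FF,DD},
\be\label{Nasy}
e^{-f_0|\La|}N_\alpha\to\theta_\alpha/\eta\quad(\alpha\ne(++)),\qquad
e^{-f_0|\La|}N_{++}\to\sqrt\rho\,\eta^2 .
\ee
For $\alpha_1=-$ one also has \cite[Sec.~2 and App.~A.1]{GM}
\be\label{Ncyl}
\lim_{L\to\infty}|\La|^{-1}\log N_\alpha=f_0+\frac\pi{12\ell^2}+o(\ell^{-2}).
\ee
Finally, at $t_0$ the logarithmic derivative of \eqref{free} is exactly
proportional to $|\La|$ for $\alpha\ne(++)$, with the same constant in the three
cases. Hence the two decoupled layers satisfy
\be\label{Nene}
\partial_\beta\log Z(\La_{\ell,\ell})=u(0)\,\ell^2+
\frac{8\eta^3}{\theta_2+\theta_3+\theta_4}\,\ell\,(1+o(1)).
\ee

\section{The interacting case}\label{sec3}

Since $Z(\La_{\ell,L})=Z(\La_{L,\ell})$ and
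$Z_{\rm orb}(x,\rho)=Z_{\rm orb}(x,1/\rho)$, we assume $L\ge\ell$, and from now
on $\rho=L/\ell$. A \emph{sector} is a pair $\ba=(\alpha^1,\alpha^2)$ of boundary
conditions, one for each layer. It is \emph{gapped} if both layers are
antiperiodic in direction $1$. We abbreviate ${\sf P}=(++,++)$,
${\sf A}=(--,--)$ and ${\sf M}=(++,--)$.

Three large constants are chosen in this order: an odd integer $K$, a number $h$,
and an integer $j_0$. We write $C$ for constants independent of all three, and
$B$ for constants that may depend on $K$ and $h$.

\subsection{Grassmann representation and effective potentials}\label{sec31}

The fields are now $\psi^a_\omega(\xx)$, with layer $a=1,2$, chirality
$\omega=\pm$ and $\xx\in\RR^2$. A \emph{potential} is a series
$W=\sum_{n=2,4,\dots}\int W_n\,\psi\cdots\psi$ that is even in each layer. Its
kernels $W_n$ are antisymmetric complex measures on $(\RR^2)^n$, carrying the
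indices $a,\omega$ and invariant under $\ZZ^2$. For $N=4,8$, let $\cB_N$ be the
Banach space with norm
\be\label{norm}
\|W\|_N=\sum_nh^n\sum_{\rm indices}\int_{\xx_1\in[0,1)^2}
\big(1+\diam\{\xx_1,\dots,\xx_n\}\big)^N\,|W_n| .
\ee
By $\ZZ^2$ invariance it does not matter which point is confined to the unit
cell. We call $W$ \emph{symmetric} if it is invariant under \eqref{sym} and under
the exchange of layers combined with the translation by $\bd$. It is \emph{real}
if it is invariant under conjugation, and \emph{chiral} if it is invariant under
$\psi_+\to-\psi_+$.

Fix a smooth radial function $0\le\chi\le1$, equal to $1$ for $|p|\le1$ and to
$0$ for $|p|\ge2$. Let $Q$ be the operation that multiplies every field by
$\chi(p/2)$ in momentum space, and define
\[
U_\nu=Q\!\int(\cE^1+\cE^2),\qquad U_z=Q(\psi,D\psi),\qquad
U_g=Q\!\int\cE^1\cE^2 .
\]
Call a potential \emph{irrelevant} if, after averaging over all translations, the
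Fourier transform of $W_2$ vanishes to first order at $p=0$ and that of $W_4$
vanishes at $p=0$. Every symmetric potential is uniquely of the form
\be\label{loc}
W=\nu_0U_\nu+zU_z+g_0U_g+I,\qquad I\text{ irrelevant}.
\ee
Indeed, $W_2$ is diagonal in $a$, and its average does not depend on $a$. Among
bilinears with at most one derivative, the rotation allows only $\cE$ and the two
terms $\psi_\omega(\partial_1+i\omega\partial_2)\psi_\omega$, and the reflection
exchanges these two. The only quartic monomial without derivatives is
$\cE^1\cE^2$. The coefficient $z=z(W)$ is a first moment of $W_2$, and we use the
same moment to define $z(W)$ on all of $\cB_4$.

Let $\La$ be a rectangular torus with real sides, and let $W$ be invariant under
its periods. The \emph{fold} of $W$ is obtained by evaluating $W$ on fields in
the sector $\ba$, with $\xx_1$ restricted to a fundamental domain. For a symbol
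$\tilde D$ we define
\be\label{cZ}
\cZ_{\La,\ba}(W;\tilde D)=\int d\vartheta\;\EE_{\chi\tilde D^{-1}}\,e^{-W}.
\ee
Here $W$ is folded, the Gaussian expectation runs over the modes $p\ne0$, and
each layer with boundary condition $(++)$ has a constant mode
$|\La|^{-1/4}\vartheta_\pm$. This is a finite dimensional integral. The symbols
we use are $D$ and
\[
D_j(p)=K^{j_0+j}D_{\rm lat}(p/K^{j_0+j}),\qquad j\ge0 .
\]
On $|p|\le2$, $D_j-D$ and each of its derivatives are $O(K^{-j_0-j})$.

\begin{lemma}\label{lem:init}
For $(\beta,\la)$ in a complex neighborhood of $(\beta_0,0)$,
\be\label{sectors}
Z(\La)=\frac14\sum_\ba\varsigma_{\alpha^1}\varsigma_{\alpha^2}Z_\ba,\qquad
Z_\ba=N_{\alpha^1}N_{\alpha^2}\,e^{|\La|e^{\La,\ba}}\,
\cZ_{\La/K^{j_0},\ba}(W^{\La,\ba};D_0),
\ee
with $e^{\La,\ba}$ and $W^{\La,\ba}\in\cB_4$ analytic in $(\beta,\la)$. There are
an analytic function $e$ and an analytic family of symmetric potentials
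$W\in\cB_8$, independent of $\La$ and $\ba$, such that
\[
|e^{\La,\ba}-e|+\|W^{\La,\ba}-W\|_4\le{\rm const}\,(|\la|+|\beta-\beta_0|)\,\ell^{-4}.
\]
The potential $W$ is real for real parameters and vanishes at $(\beta_0,0)$. At
that point $\partial_\beta W$ is quadratic, with $\nu_0\ne0$.
\end{lemma}

The proof is in Appendix \ref{app:init}.

\subsection{A solvable reference model}\label{sec32}

Define
\[
T_\alpha(x,\rho)=\sum_{n_+,n_-\in\ZZ_\alpha}
(-\alpha_2)^{\lfloor n_+\rfloor+\lfloor n_-\rfloor}\,
q^{\,x(n_++n_-)^2/4+(n_+-n_-)^2/4x}
\]
and
\be\label{Phi}
\Phi_\ba(x,\rho)=\begin{cases}
T_\alpha/\theta_\alpha^2&\text{if }\alpha^1=\alpha^2=\alpha\ne(++),\\
T_{++}/(\rho\eta^6)&\text{if }\ba={\sf P},\\
1&\text{if }\alpha^1\ne\alpha^2\text{ and neither is }(++),\\
0&\text{otherwise}.\end{cases}
\ee
The next lemma concerns formal power series in $\ka$ and $\mu$, modulo $\mu^2$.
Its estimates are meant coefficient by coefficient, uniformly in $L\ge\ell\ge1$.
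We put
\[
\gamma=\frac\ka{4\pi},\qquad x_\ka=\frac{1-\gamma}{1+\gamma}.
\]

\begin{lemma}\label{lem:ref}
There are formal series $W^{\rm ref}$ and $W^{{\rm ref},\La,\ba}$ without
constant term, whose coefficients are potentials invariant under all
translations, with $\|W^{{\rm ref},\La,\ba}-W^{\rm ref}\|_4=O(\ell^{-4})$. The
coefficients of $W^{\rm ref}$ lie in $\cB_8$, are symmetric and real, and at
$\mu=0$ are chiral. The coefficient of $\mu$ is $U_\nu$, and that of $\ka$ is
quartic with $g_0=-1$.

Let $\cZ^{\rm ref}_\ba=\cZ_{\La,\ba}(W^{{\rm ref},\La,\ba};D)$. There is a series
$f^{\rm ref}(\ka)$ such that, at $\mu=0$,
\begin{align}
\cZ^{\rm ref}_\ba&=\exp\big\{|\La|\big(f^{\rm ref}+O(\ell^{-4})\big)\big\}\,
\Phi_\ba(x_\ka,\rho),\label{ref1}\\
\partial_\mu\cZ^{\rm ref}_{\sf M}\big/\cZ^{\rm ref}_{\sf A}
&=-\exp\big\{(2-x_\ka)\log\ell+O(1)\big\}\qquad\text{if }\rho=1.\label{ref2}
\end{align}
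\end{lemma}

We prove this in Section \ref{sec4}. We shall also use two first order formulas,
valid on every torus:
\be\label{first}
\cZ_{\La,{\sf P}}(sU_g;D)=-s+O(s^2),\qquad\cZ_{\La,{\sf A}}(sU_g;D)=1+O(s^2).
\ee
They hold because the four fields in $U_g$ cannot be contracted with each other,
and in the sector ${\sf P}$ they are replaced by the four constant modes. The
same argument gives $\cZ^{\rm ref}_{\sf P}=\ka+O(\ka^2)$ at $\mu=0$. Hence
$\Phi_{\sf P}(x_\ka,\rho)=\ka+O(\ka^2)$.

\subsection{Renormalization group analysis}\label{sec33}

One RG step consists of three exact operations on \eqref{cZ}. We describe them
for the symbol $D_j$.
\begin{enumerate}
\item Let $m(p)=\chi(2p)$ and $M=e^{-z(W)m}$. Since $\chi=1$ on the support of
$m$, the change of variables $\psi\to M\psi$ produces a Jacobian and replaces $W$
by
\be\label{wave}
W'(\psi)=W(M\psi)+\tfrac12\big(\psi,(M^2-1)D_j\psi\big).
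\ee
This is the wave function renormalization.
\item Integrate out the part of the field with covariance
$\Gamma_j=(\chi(p)-\chi(Kp))D_j^{-1}$.
\item Write the remaining field as $K^{-1/2}\psi(\xx/K)$, which leaves
$\vartheta$ unchanged. Then apply $Q$, which acts as the identity on the new
field.
\end{enumerate}

\begin{lemma}\label{lem:step}
For suitable $K$ and $h$, and all large $j_0$, these operations define analytic
maps $\cR_j^\La$ (with values in $\cB_4$) and $F_j^\La$ (with values in
$\mathbb C$) on a fixed ball of $\cB_4$, for every sector and every torus with
$\ell\ge1$. They vanish at $0$ and have Lipschitz constants at most $K^2$ and $B$
respectively. Their infinite volume versions $\cR_j,F_j$ are also analytic on a
ball of $\cB_8$, and $\cR_j$ preserves symmetry and reality. The same holds with
$D$ in place of $D_j$; we then omit the index $j$. Furthermore:
\begin{enumerate}
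\item[(a)] If $W$ is invariant under the periods of $\La$, then $\cR_j^\La W$ is
invariant under those of $\La/K$, and
\be\label{step}
\cZ_{\La,\ba}(W;D_j)=e^{|\La|F_j^\La(W)}\cZ_{\La/K,\ba}(\cR_j^\La W;D_{j+1}).
\ee
\item[(b)] $\|\cR_j^\La W-\cR_jW\|_4+|F_j^\La(W)-F_j(W)|\le B\ell^{-4}\|W\|_8$.
\item[(c)] Replacing $D_j$ by $D$ changes each map by at most
$BK^{-j_0-j}\|W\|_N$ in the corresponding norm.
\item[(d)] The derivative $\cL=\cR'(0)$ satisfies $\cL U_\nu=KU_\nu$ and
$\cL U_g=U_g$. In the symmetric subspace of $\cB_8$, the span of $U_\nu$ and
$U_g$ has a closed invariant complement on which $\cL$ has spectral radius at
most $1/4$.
\item[(e)] Both $\cL$ and $\cR_j'(0)$ do not increase the degree. They multiply
$\nu_0$ by $K$ on quadratic potentials, and preserve $g_0$ on potentials of
degree at most four.
\end{enumerate}
\end{lemma}

The proof is in Appendix \ref{app:step}. We write
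$W=\nu(W)U_\nu+g(W)U_g+w(W)$ for the spectral decomposition in (d). By (e),
$g=g_0$ on potentials of degree at most four.

\medskip\noindent{\it Candidate fixed points.}
By (d) and the implicit function theorem, the $\nu$ and $w$ components of
$\cR W=W$ can be solved for each small value $g$ of the remaining coordinate.
This gives analytic functions $W_*(g)=gU_g+O(g^2)$ and $b(g)=O(g^2)$ with
\be\label{beta}
\cR W_*(g)=W_*(g)+b(g)U_g .
\ee
The map $\cR$ preserves chirality and invariance under all translations. By
uniqueness, $W_*(g)$ has both properties, and it is real for real $g$. We shall
prove that $b\equiv0$. Until then we use the modified maps
\[
\tilde\cR_jW=\cR_jW-b(g(W))U_g,\qquad\tilde\cR W=\cR W-b(g(W))U_g .
\]
Each $W_*(g)$ is a fixed point of $\tilde\cR$.

\begin{lemma}\label{lem:stable}
Consider either $W_{j+1}=\tilde\cR_jW_j$, with $j_0$ large, or
$W_{j+1}=\tilde\cR W_j$. In the symmetric subspace of $\cB_8$ there are an
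analytic hypersurface through $0$, and an analytic function $g_\infty$ on it,
such that for $W_0$ on the hypersurface
\be\label{conv}
\|W_j-W_*(g_\infty)\|_8\le B\,2^{-j}\|W_0\|_8 .
\ee
Both are compatible with conjugation. In the second case the hypersurface
contains every small symmetric chiral potential, and
$g_\infty=g(W_0)+O(\|W_0\|_8^2)$.
\end{lemma}

\begin{proof}
Choose an equivalent norm in which $\|\cL\|\le1/3$ on the complement in (d). Put
$W_j=W_*(g_\infty)+y_j$, so that $y_{j+1}=\cL y_j+n_j(y_j)$. By (c),
$\|n_j(0)\|\le BK^{-j_0-j}|g_\infty|$, and $n_j$ has Lipschitz constant at most
$B(|g_\infty|+\|y_j\|+K^{-j_0})$. Given small $g_\infty$ and $w_0$, consider
\[
w(y_j)=\cL^jw_0+\sum_{i<j}\cL^{j-1-i}w(n_i),\quad
g(y_j)=-\sum_{i\ge j}g(n_i),\quad
\nu(y_j)=-\sum_{i\ge j}K^{j-1-i}\nu(n_i).
\]
The right side is a contraction on a small ball for the norm
$\sup_j2^j\|y_j\|$, so the solution is unique and analytic in $(g_\infty,w_0)$.
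The map $(g_\infty,w_0)\mapsto(g(W_0),w(W_0))$ has derivative
$1+O(BK^{-j_0})$ at $0$, and exactly $1$ in the second case. Inverting it shows
that the initial points form an analytic graph over $(g,w)$. In the second case
the construction can be carried out inside the chiral subspace, where $\nu=0$,
and so it covers a neighborhood of $0$ in that subspace.
\end{proof}

\noindent{\it The flow in finite volume.}
Let $\La$ be a torus with $\ell\ge1$. Put $\La_j=\La/K^j$ and $\ell_j=\ell/K^j$,
and let $n$ be the first index with $\ell_n<1$. Suppose that
\be\label{hyp}
W_{j+1}=\cR_jW_j+P_j,\qquad\|W_j\|_8\le r\quad(j\le n),\qquad
\|W_0^\La-W_0\|_4\le r\ell^{-4},
\ee
where each $P_j$ is a multiple of $U_g$ and $W_0^\La$ is invariant under the
periods of $\La$. Either choice of symbols is allowed. Define
$W_{j+1}^\La=\cR_j^{\La_j}W_j^\La+P_j$ and
\be\label{Xi}
\Xi_\ba=\exp\Big\{\sum_{j<n}|\La_j|\big[F_j^{\La_j}(W_j^\La)-F_j(W_j)\big]\Big\}\,
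\cZ_{\La_n,\ba}(W_n^\La;D_n).
\ee
If all $P_j$ vanish, \eqref{step} gives
\be\label{XiZ}
\cZ_{\La,\ba}(W_0^\La;D_0)=\exp\Big\{|\La|\sum_{j<n}K^{-2j}F_j(W_j)\Big\}\,\Xi_\ba .
\ee

\begin{lemma}\label{lem:fs}
Let $r$ be small, depending only on $K$ and $h$.
\begin{enumerate}
\item[(a)] $\Xi_\ba$ is bounded uniformly in $\ell$ when $\rho$ is bounded. In
gapped sectors $\Xi_\ba=e^{O(\rho)}$ for all $\rho\ge1$.
\item[(b)] Suppose that $P_j=0$, and that $(W_j)_{j\ge0}$ does not depend on
$\La$ and converges in $\cB_8$ to a fixed point $W_*(g)$ of $\cR$. Put
\[
f=\sum_{j\ge0}K^{-2j}F_j(W_j),\qquad
\Psi_\ba^\La=e^{-f|\La|}\cZ_{\La,\ba}(W_0^\La;D_0).
\]
Let $\Psi^\La_{*\ba}(g)$ be the same quantity for the symbol $D$ and
$W_j=W_0^\La=W_*(g)$. As $\ell\to\infty$, $\Psi_\ba^\La-\Psi^\La_{*\ba}(g)\to0$
if $\rho$ is bounded. In gapped sectors,
$\rho^{-1}(\log\Psi^\La_\ba-\log\Psi^\La_{*\ba}(g))\to0$ uniformly in $\rho$.
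\end{enumerate}
\end{lemma}

\begin{proof}
Let $d_j=\|W_j^\La-W_j\|_4$. By Lemma \ref{lem:step},
$d_{j+1}\le K^2d_j+Br\ell_j^{-4}$. Since $\ell_{j+1}^{-4}=K^4\ell_j^{-4}$,
induction gives
\be\label{dj}
d_j\le B'r\,\ell_j^{-4}\qquad(j\le n).
\ee
As $\ell_n\ge1/K$, this also keeps $W_j^\La$ in the domain of the maps. The
$j$-th term of the exponent in \eqref{Xi} is therefore $O(\rho\ell_j^{-2})$, and
the sum is $O(\rho)$. In a gapped sector $\La_n$ has no momentum with $|p|\le2$,
so the last factor is $1$. In general that factor is an integral over a number of
modes bounded in terms of $\rho$. It is then bounded and Lipschitz in $W_n^\La$
and in the symbol. This proves (a).

For (b), let $W_{*j}^\La$ be the finite volume trajectory of the fixed point, and
$\Delta_k=\|W^\La_{n-k}-W^\La_{*,n-k}\|_4$. For fixed $k'$, \eqref{dj} gives
$\Delta_{k'}\le BK^{-4k'}+o(1)$ as $\ell\to\infty$. The Lipschitz bound and Lemma
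\ref{lem:step}(c) then give, for $k\le k'$,
\[
\limsup_{\ell\to\infty}\Delta_k\le K^{2(k'-k)}BK^{-4k'}.
\]
Letting $k'\to\infty$, we find $\Delta_k\to0$ for each $k$. The $(n-k)$-th term
of the exponent in \eqref{Xi} is $O(\rho K^{-2k})$. By dominated convergence, the
two exponents differ by $o(\rho)$. The two tails $\sum_{j\ge n}|\La_j|F_j(W_j)$
are $O(\rho)$ and also differ by $o(\rho)$. When $\rho$ is bounded, the last
factors in \eqref{Xi} differ by $o(1)$.
\end{proof}

\subsection{Computation of the finite size corrections}\label{sec34}

We use the reference model as follows. Fix $k$, and truncate the series of Lemma
\ref{lem:ref} at order $\ka^k$. The truncations are polynomials, so the lemmas
above apply to them for complex $\ka$ in a disc that depends on $k$ but not on
$\La$. Truncation does not change Taylor coefficients of order at most $k$.
Hence \eqref{ref1} and \eqref{ref2} remain true to that order. Cauchy's estimate
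turns bounds on the disc into bounds on these coefficients.

\medskip\noindent{\it Step 1: the beta function vanishes.}
Suppose that $b(g)=b_kg^k+O(g^{k+1})$ with $b_k\ne0$. Take $\rho=1$ and $\mu=0$,
and let $W_j$ be the $\tilde\cR$ trajectory of the truncated reference potential.
This potential is chiral, so Lemma \ref{lem:stable} applies. Thus \eqref{hyp}
holds on a fixed disc, with
\[
P_j=-b(g(W_j))U_g=-b_k(-\ka)^kU_g+O(\ka^{k+1}),
\]
because $g(W_j)=-\ka+O(\ka^2)$ for every $j$. Identity \eqref{step} now reads
\[
\cZ_{\La_j,\ba}(W_j^\La;D)=e^{|\La_j|F^{\La_j}(W_j^\La)}\,
\cZ_{\La_{j+1},\ba}(W_{j+1}^\La-P_j;D).
\]
Modulo $\ka^{k+1}$, the term $P_j$ acts only through the first order formulas
\eqref{first}. It has no effect in the sector ${\sf A}$, and it adds
$-b_k(-\ka)^k$ in the sector ${\sf P}$. After $n$ steps,
\[
\frac{\cZ^{\rm ref}_{\sf P}}{\cZ^{\rm ref}_{\sf A}}
=\frac{\Xi_{\sf P}}{\Xi_{\sf A}}-n\,b_k(-\ka)^k+O(\ka^{k+1}).
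\]
The Taylor coefficients of the left side are bounded as $\ell\to\infty$, by
\eqref{ref1}. Those of $\Xi_{\sf P}/\Xi_{\sf A}$ are bounded by Lemma
\ref{lem:fs}(a). Since $n\to\infty$, this is a contradiction. Hence $b\equiv0$,
the modified maps are the true ones, and $W_*(g)$ is a line of fixed points.

\medskip\noindent{\it Step 2: the partition function of the fixed points.}
We claim that there is an analytic function $x(g)=1+g/2\pi+O(g^2)$, real for real
$g$, such that as $\ell\to\infty$
\begin{align}
\Psi^\La_{*\ba}(g)&\to\Phi_\ba(x(g),\bar\rho)&&\text{if }\rho\to\bar\rho<\infty,
\label{lim1}\\
\rho^{-1}\log\Psi^\La_{*\ba}(g)&\to0&&\text{if }\rho\to\infty
\text{ and $\ba$ is gapped}.\label{lim2}
\end{align}
By Lemma \ref{lem:fs}, the left sides are uniformly bounded analytic functions on
a disc $|g|<\bar g$ whose radius does not depend on $\bar\rho$.

The truncated reference trajectory converges to $W_*(g_\infty(\ka))$. As $k$
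grows, the functions $g_\infty(\ka)$ define a real formal series
$-\ka+O(\ka^2)$. Let $\ka(g)$ be its formal inverse. In the sector ${\sf A}$ with
$\rho=1$, $\log\Psi^\La_{\sf A}$ is bounded. By \eqref{ref1}, the constant $f$ of
this trajectory must therefore agree with $f^{\rm ref}$ to order $k$.

Lemma \ref{lem:fs}(b) and \eqref{ref1} now show that each Taylor coefficient of
$\Psi^\La_{*\ba}(g)$ converges to the corresponding coefficient of the formal
series $\Phi_\ba(x_{\ka(g)},\bar\rho)$. By boundedness, this series converges on
the disc and is the limit of $\Psi^\La_{*\ba}(g)$. Since
$\Phi_{\sf P}(x_\ka,1)=\ka+O(\ka^2)$ is an invertible analytic function of $\ka$,
the series $\ka(g)$ itself converges. We obtain \eqref{lim1} with
$x(g)=x_{\ka(g)}$. The same argument gives \eqref{lim2}, because in gapped
sectors each coefficient of $\log\Phi_\ba(x_\ka,\rho)$ tends to $0$ as
$\rho\to\infty$.

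\medskip\noindent{\it Step 3: the expanding eigenvalue.}
For small $g$, the derivative $\cR'(W_*(g))$ on symmetric potentials has a simple
eigenvalue $\Upsilon(g)$ near $K$, analytic in $g$. The rest of its spectrum lies
in the disc of radius $2$. We claim that
\be\label{Ups}
\Upsilon(g)=K^{2-x(g)}.
\ee
There is a norm, equivalent to $\|\cdot\|_8$ uniformly in $g$, in which this
derivative has norm $|\Upsilon|$. Let $W_j$ satisfy \eqref{conv}, and let
$W_j+y_j$ be another symmetric trajectory. In that norm
\[
\|y_{j+1}\|\le\big(|\Upsilon|+B2^{-j}+B\|y_j\|\big)\|y_j\| .
\]
By induction, for a small constant $r'$,
\be\label{window}
\|y_0\|\le r'|\Upsilon|^{-n}\quad\Longrightarrow\quad
\|y_j\|\le B|\Upsilon|^j\|y_0\|\quad(j\le n).
\ee
So Lemma \ref{lem:fs}(a) applies to the perturbed trajectory.

Take the truncated reference potential with $\rho=1$ and
$|\mu|\le{\rm const}\,|\Upsilon|^{-n}$, where
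$\Upsilon=\Upsilon(g_\infty(\ka))$. The ratio
$\cZ_{\sf M}/\cZ_{\sf A}=\Xi_{\sf M}/\Xi_{\sf A}$ is bounded there. By Cauchy's
estimate in $\mu$,
\[
H(\ka)=\Upsilon^{-n}\,\partial_\mu(\cZ_{\sf M}/\cZ_{\sf A})\big|_{\mu=0}
\]
is bounded and analytic on a fixed disc. Also $H(0)=-\ell/K^n\in[-1,-1/K]$, so
$\log(-H)$ has bounded Taylor coefficients. Recall that $\cZ^{\rm ref}_{\sf M}=0$
at $\mu=0$. By \eqref{ref2}, the coefficients of
$n\log\Upsilon-(2-x_\ka)\log\ell$ are then bounded up to order $k$. Dividing by
$n$ and letting $\ell\to\infty$ gives \eqref{Ups} to order $k$, and $k$ is
arbitrary.

\medskip\noindent{\it Step 4: the critical temperature.}
We return to the lattice model, with $W_0=W(\beta,\la)$ from Lemma
\ref{lem:init}. Vectors tangent at $0$ to the hypersurface of Lemma
\ref{lem:stable} stay bounded under the linearized flow, by \eqref{conv}. The
vector $\partial_\beta W(\beta_0,0)$ grows like $K^j$, by Lemma
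\ref{lem:step}(e), so it is transversal. The implicit function theorem gives a
real analytic $\beta_c(\la)$ for which $W_0$ lies on the hypersurface. We define
\[
x(\la)=x(g_\infty(W_0)),\qquad
f_n(\beta,\la)=2f_0+e+K^{-2j_0}\sum_{j<n}K^{-2j}F_j(W_j),\qquad
f_\infty=\lim_{n\to\infty}f_n(\beta_c(\la),\la).
\]
The functions $x$ and $f_\infty$ are real analytic in $\la$. Below, Lemma
\ref{lem:fs} is applied to the torus $\La/K^{j_0}$.

\medskip\noindent{\it Proof of (ii).}
We combine \eqref{Nasy}, \eqref{sectors}, Lemma \ref{lem:fs}(b) and \eqref{lim1}.
The limit of $e^{-f_\infty|\La|}Z_\ba$ is $T_\alpha/\eta^2$ in the four sectors
$(\alpha,\alpha)$. It is $\theta_{\alpha^1}\theta_{\alpha^2}/\eta^2$ in the other
twelve, with $\theta_{++}=0$.

Summing $T_\alpha$ over $\alpha_2$ doubles the terms with
$\lfloor n_+\rfloor+\lfloor n_-\rfloor$ even and cancels the others. In the
surviving terms $n_+-n_-=2n$ is even, while $m=n_++n_-$ is even for $\alpha_1=-$
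and odd for $\alpha_1=+$. Hence
$\sum_\alpha T_\alpha=2\sum_{m,n\in\ZZ}q^{xm^2/4+n^2/x}$, and
\[
e^{-f_\infty|\La|}Z(\La)\to\frac1{2\eta^2}\sum_{m,n}q^{xm^2/4+n^2/x}
+\frac{\theta_2\theta_3+\theta_3\theta_4+\theta_2\theta_4}{2\eta^2}.
\]
This equals \eqref{orb}, because $\theta_2\theta_3\theta_4=2\eta^3$.

\medskip\noindent{\it Proof of (i).}
For fixed $\ell$ we have $Z(\La)=\Tr\mathcal T^L$. The transfer matrix
$\mathcal T$ acts on the configurations of a fixed number of consecutive rows. It
is nonnegative and primitive, and it commutes with the spin flip of each layer.
Its Perron--Frobenius eigenvector is invariant under both flips. If $\Pi$ is the
projection on the invariant vectors, $L^{-1}\log Z(\La)$ and
$L^{-1}\log\Tr(\Pi\mathcal T^L)$ therefore have the same limit.

The trace $\Tr(\Pi\mathcal T^L)$ is the average of the four partition functions
in which each layer is periodic or antiperiodic in direction $2$. By the remark
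after \eqref{grass}, all terms with $\alpha_1=+$ cancel in this average, and
\[
\Tr(\Pi\mathcal T^L)=\frac14\sum_{\ba\ \rm gapped}Z_\ba .
\]
These four terms are real. They do not vanish along the critical curve, by Lemma
\ref{lem:fs}(a), so they are positive, as they are at $\la=0$. Now let
$\ell\to\infty$, with $L=L(\ell)$ growing as fast as we like. By \eqref{Ncyl},
Lemma \ref{lem:fs}(b) and \eqref{lim2}, each of them satisfies
\[
|\La|^{-1}\log Z_\ba=f_\infty+2\cdot\frac\pi{12\ell^2}+o(\ell^{-2}).
\]
This proves \eqref{cyl}.

\medskip\noindent{\it Proof of (iii).}
Let $\rho=1$, and let $\la$ be complex and small. By \eqref{window} and
\eqref{XiZ}, for $|\beta-\beta_c(\la)|\le{\rm const}\,|\Upsilon|^{-n}$ we have
$Z(\La)=e^{|\La|f_n}\,\Xi$, with $\Xi$ bounded and analytic. At $(\beta_0,0)$,
$\Xi$ has a positive limit. By Cauchy's estimate in $\la$, it stays away from $0$
on the critical curve when $\la$ is small.

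By \eqref{window}, the $\beta$ derivative of the $j$-th term of $f_n$ on that
curve is $O(K^{-2j}|\Upsilon|^j)$. Hence $\partial_\beta f_n$ converges to an
analytic function $u(\la)$, with error $O(K^{-2n}|\Upsilon|^n)$. It follows that
\[
\Upsilon^{-n}\big(\partial_\beta\log Z(\La_{\ell,\ell})-u\,\ell^2\big)
\]
is analytic in $\la$ and bounded uniformly in $\ell$. At $\la=0$ it lies between
two positive constants, by \eqref{Nene}. The same is then true for small real
$\la$. By \eqref{Ups}, $\Upsilon^n$ is comparable to $\ell^{2-x}$, which proves
\eqref{ene}.\qed

\medskip\noindent{\bf Remark.}
In the Ashkin--Teller and eight-vertex models there are two coupled pairs of
bonds per site, and $(1-t_0^2)E_b=-2\cE$ on constant $\psi$. So
$g_\infty=-8\la+O(\la^2)$ by Lemma \ref{lem:step}(e), and Step 2 gives
$x=1-4\la/\pi+O(\la^2)$.

\section{Solution of the reference model}\label{sec4}

We now prove Lemma \ref{lem:ref}. Let $J_\omega=i\psi^1_\omega\psi^2_\omega$, so
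that $J_+J_-=-\cE^1\cE^2$. Let $V$ be the function with Fourier transform $\chi$,
and put $\chi_\eps(p)=\chi(\eps p)$. The reference model is the formal series
\be\label{thirring}
\cZ^\eps_\ba=\int d\vartheta\;\EE_{\chi_\eps D^{-1}}
\exp\Big\{-\ka\iint J_+(\xx)V(\xx-\yy)J_-(\yy)-\mu\int(\cE^1+\cE^2)\Big\},
\ee
with the interaction folded on $\La$. We compute its limit as $\eps\to0$ in two
ways.

\medskip\noindent{\it The effective potential.}
Integrate out the field with covariance $\Gamma_\eps=(\chi_\eps-\chi)D^{-1}$ and
apply $Q$. Each coefficient of the result is a finite sum of connected Feynman
graphs, made of open fermion chains and closed fermion loops joined by $V$ lines.
The $V$ lines and the external legs carry bounded momenta. So do the chains,
which are therefore independent of $\eps$ for small $\eps$.

A closed loop cannot contain the single $\mu$ vertex, which changes the
chirality. It has even length, because each $J$ changes the layer. A loop of
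length at least four is absolutely convergent, with all its derivatives in the
incoming momenta. The loop of length two,
$\int\Gamma_\eps(p)\Gamma_\eps(p+k)\,d^2p$, vanishes at $k=0$ by rotation
symmetry, and its derivatives in $k$ are absolutely convergent. In the plane,
each graph thus converges as $\eps\to0$ to a smooth, compactly supported function
of the external momenta. Its kernel lies in $\cB_8$. This defines $W^{\rm ref}$,
and its symmetries and first order terms are read off from \eqref{thirring}.

On the torus the loop integrals become Riemann sums. These sums make sense for
arbitrary external momenta, and so they define kernels in the plane whose folds
are the torus graphs. This defines $W^{{\rm ref},\La,\ba}$. All derivatives of
positive order of the integrands in the loop momenta are integrable, uniformly in
$\eps$. By Poisson summation the sums converge as $\eps\to0$, and they differ
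from the integrals by $O(\ell^{-4})$ in every $C^N$ norm. The same holds for the
vacuum graphs, which do not depend on $\mu$. We conclude that, for some series
$e^{\rm ref}(\ka)$,
\be\label{way1}
\lim_{\eps\to0}\cZ_\ba^\eps
=\exp\big\{|\La|(e^{\rm ref}+O(\ell^{-4}))\big\}\,\cZ^{\rm ref}_\ba .
\ee

\noindent{\it Fermions in an external field.}
We write the quartic factor in \eqref{thirring} as the formal Gaussian average of
$\exp\sum_\omega\int A_\omega J_\omega$. Here
$A_\omega(\xx)=\sum_kA_\omega(k)e^{ik\cdot\xx}$ has the periodicity of $J$, and
the only nonzero covariances are
\be\label{covA}
\langle A_+(k)A_-(-k)\rangle=-\ka\chi(k)/|\La| .
\ee
Only finitely many modes occur. Each order in $\ka$ involves finitely many Taylor
coefficients in $A$, so we may let $\eps\to0$ in each of these.

At $\mu=0$ the two chiralities decouple. Fix one of them, and write $D$ for
$ip_\omega$. The action of $(\psi^1,\psi^2)$ is given by the matrix
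\be\label{mat}
\begin{pmatrix}D&-iA\\iA&D\end{pmatrix}.
\ee
If $\alpha^1=\alpha^2$, its Pfaffian is the determinant of $D-A$ on the momenta
$\La^*_{\alpha^1}$. If $\alpha^1\ne\alpha^2$, the substitution
$\psi^2\to-i\psi^2$ conjugates \eqref{mat} to $D-A$ on the momenta
$\La^*_{\alpha^1}\cup\La^*_{\alpha^2}$, and the Pfaffian is the square root of
that determinant. Let $d=1$ in the first case and $d=2$ in the second.

Write $A=A_0+A'$, where $A_0$ is constant, $A'=D\phi$, and $\phi$ has no constant
mode. Let $G=(D-A_0)^{-1}$, and let $G_\eps=\chi_\eps/(D-\chi_\eps A_0)$ be its
version with cutoff. If $p=0$ is an allowed momentum, we take $A_0$ on a small
circle around $0$. The Taylor coefficients in $A_0$ of the full determinant are
then recovered by Cauchy's formula. We claim that, order by order in $A'$,
\be\label{det}
\lim_{\eps\to0}\log\det(1-G_\eps A')=-d\,\mathcal I(\phi),\qquad
\mathcal I(\phi)=\frac{|\La|}{8\pi}\sum_k|k|^2\phi(k)\phi(-k).
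\ee
The first order term vanishes. For $s\ge3$, $\Tr(G_\eps A')^s$ converges to the
absolutely convergent sum $\Tr(GA')^s$. Since $[\phi,G]=GA'G$ and $\phi$ commutes
with $A'$,
\[
(s-1)(GA')^s=[\phi,(GA')^{s-1}].
\]
In momentum space $\phi$ and $(GA')^{s-1}$ are band matrices, and the entries of
the second are $O(|p|^{1-s})$. The trace of the commutator over $|p|\le R$
reduces to $O(R)$ boundary terms, each $O(R^{1-s})$. Hence $\Tr(GA')^s=0$.

For $s=2$ we may replace $G_\eps$ by $\chi_\eps G$, with an error $O(\eps)$. From
$ik_\omega G(p)G(p+k)=G(p)-G(p+k)$ we get
\begin{align*}
\frac1{d|\La|}\sum_p(\chi_\eps G)(p)\,(\chi_\eps G)(p+k)
&=\frac1{ik_\omega d|\La|}\sum_pG(p)\chi_\eps(p)
\big[\chi_\eps(p+k)-\chi_\eps(p-k)\big]\\
&\to\frac1{ik_\omega}\int\frac{d^2p}{(2\pi)^2}\,
\frac{k\cdot\nabla(\chi^2)(p)}{ip_\omega}=\frac{k_{-\omega}}{4\pi k_\omega}.
\end{align*}
Since $A'(k)A'(-k)=k_\omega^2\phi(k)\phi(-k)$, this proves \eqref{det}.

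The constant mode $A_0$ is present in the model only when
$\alpha^1=\alpha^2=\alpha$. For $\alpha\ne(++)$ it contributes
\be\label{theta}
\lim_{\eps\to0}\prod_{p\in\La_\alpha^*}\Big(1-\frac{\chi_\eps(p)A_0}{ip_\omega}\Big)
=e^{|\La|A_0^2/8\pi}\,\frac{\theta_\alpha(LA_0)}{\theta_\alpha}.
\ee
To see this, remove the cutoff, and multiply first over $p_2$ and then
symmetrically over $p_1$. Euler's product for the sine or cosine, followed by
Jacobi's triple product, gives $\theta_\alpha(LA_0)/\theta_\alpha$. In the
logarithm the odd orders vanish and the orders $\ge4$ converge absolutely. Only
the term $-\frac12A_0^2\sum_p(ip_\omega)^{-2}$ depends on the order of summation.
The iterated sum exceeds the radially cut off sum by
\[
|\La|\int\frac{d^2p}{(2\pi)^2}\,
\frac{\chi(p_1,0)-\chi(p)^2}{(ip_\omega)^2}=\frac{|\La|}{4\pi},
\]
which yields \eqref{theta}. For $\alpha=(++)$ the same argument shows that $A_0$
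times the product over $p\ne0$ tends to
\be\label{theta1}
e^{|\La|A_0^2/8\pi}\,\frac{\theta_{++}(LA_0)}{i\eta^3L}.
\ee
In that case the integral over $\vartheta$ supplies the factor
$-|\La|A_{+,0}A_{-,0}$.

\medskip\noindent{\it The Gaussian average.}
For $k\ne0$, put $a_\omega(k)=(|\La|/4\pi)^{1/2}|k|\,\phi_\omega(k)$. By
\eqref{covA}, the combinations $(a_+\pm a_-)/\sqrt2$ are independent, with formal
variances $\mp\gamma\chi(k)$. By \eqref{det} their weight is
$\exp\{-\frac12\sum_{\omega,k}a_\omega(k)a_\omega(-k)\}$. Each $k\ne0$ therefore
contributes $(1-\gamma^2\chi(k)^2)^{-1/2}$.

For the constant modes put $a_\omega=(|\La|/4\pi)^{1/2}A_{\omega,0}$, so that
$LA_{\omega,0}=(4\pi\rho)^{1/2}a_\omega$. Again $(a_+\pm a_-)/\sqrt2$ have
variances $\mp\gamma$. A Gaussian variable $a$ of variance $s$ satisfies
\[
\langle e^{a^2/2+iwa}\rangle=(1-s)^{-1/2}e^{-w^2s/(2(1-s))}.
\]
Applied to one term of the product of the two theta series, this gives
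\[
q^{(n_+^2+n_-^2)/2}\Big\langle\prod_\omega
e^{a_\omega^2/2+in_\omega(4\pi\rho)^{1/2}a_\omega}\Big\rangle
=(1-\gamma^2)^{-1/2}\,q^{\,x_\ka(n_++n_-)^2/4+(n_+-n_-)^2/4x_\ka}.
\]
The prefactor is exactly the missing term $k=0$ of the product over the modes.
This is the cancellation behind $c=1$. In the sector ${\sf P}$ the remaining
constant is $-|\La|/(i\eta^3L)^2=1/(\rho\eta^6)$. If exactly one layer has
boundary condition $(++)$, the integral vanishes at $\mu=0$, because the
integrand is even in $\psi_+$ and there is a single $\vartheta_+$. In every
sector we have obtained
\be\label{way2}
\lim_{\eps\to0}\cZ_\ba^\eps\big|_{\mu=0}
=\Phi_\ba(x_\ka,\rho)\prod_k\big(1-\gamma^2\chi(k)^2\big)^{-1/2},
\ee
where $k$ runs over all the momenta of $J$. Each coefficient of the logarithm of
the product is a Riemann sum of a smooth, compactly supported function. It equals
$|\La|({\rm const}+O(\ell^{-4}))$, with a constant that does not depend on $\ba$.
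Comparison with \eqref{way1} proves \eqref{ref1}.

\medskip\noindent{\it The mass insertion.}
In the sector ${\sf M}$ we need, for each chirality, the integral of
$\psi^a(\xx)e^{\int AJ}$ over the modes $p\ne0$. Let $G'$ be $D^{-1}$ on these
modes. In the scalar form of \eqref{mat}, and with the cutoff understood, the
integral is
\[
|\La|^{-1/4}\vartheta\;\det(1-G'A)^{1/2}\,\big[(1-G'A)^{-1}1\big](\xx).
\]
Let $[\,\cdot\,]_0$ denote the constant Fourier mode. Since $\phi$ is
antiperiodic, $[e^{\pm\phi}]_0=[\cosh\phi]_0$. From $(D-A)e^\phi=0$ we get
$(1-G'A)^{-1}1=e^\phi/[\cosh\phi]_0$.

To find the determinant, add an auxiliary constant $A_0$, and let $G'_{A_0}$ be
the restriction of $G=(D-A_0)^{-1}$ to $p\ne0$. Since
$(D-A_0-A)^{-1}=e^\phi Ge^{-\phi}$, Cramer's rule and \eqref{det} give
\[
\det(1-G'_{A_0}A)=-A_0\,\big[e^\phi Ge^{-\phi}\big]_0\;e^{-2\mathcal I(\phi)}
\longrightarrow[\cosh\phi]_0^2\,e^{-2\mathcal I(\phi)}\qquad(A_0\to0).
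\]
The integral is therefore $|\La|^{-1/4}\vartheta\,e^{-\mathcal I(\phi)}e^\phi$.
In the original variables, $e^\phi$ stands for the vector
$(\cosh\phi,-i\sinh\phi)$. Combining the two chiralities, the insertion of
$\cE^1+\cE^2$ produces
$|\La|^{-1/2}\cosh(\phi_+-\phi_-)\,e^{-\mathcal I(\phi_+)-\mathcal I(\phi_-)}$.

With this weight, $(a_+-a_-)/\sqrt2$ has variance $\gamma\chi/(1+\gamma\chi)$.
Hence
\[
\lim_{\eps\to0}\partial_\mu\cZ^\eps_{\sf M}=-|\La|^{1/2}
\prod_k(1-\gamma^2\chi(k)^2)^{-1/2}\,
\exp\Big\{\frac{4\pi}{|\La|}\sum_k\frac1{|k|^2}\,
\frac{\gamma\chi(k)}{1+\gamma\chi(k)}\Big\}.
\]
For $\rho=1$ the exponent is
$\frac{2\gamma}{1+\gamma}\log\ell+O(1)=(1-x_\ka)\log\ell+O(1)$. Together with
\eqref{way1} and \eqref{way2}, this gives \eqref{ref2}. The proof of Lemma
\ref{lem:ref} is complete.\qed

\appendix
\section{Estimates on a single integration}

\subsection{The tree expansion}\label{app:tree}

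Let $\Gamma$ be a covariance with a smooth symbol, either compactly supported or
defined on the Brillouin torus. Let $\Gamma^\La$ be its periodization in the
sector $\ba$. We use the tree formula for truncated expectations
\cite{GK,Le,AR}:
\be\label{tree}
\EE^T(W^1;\dots;W^s)=\sum_T\int dP_T(u)\;
e^{\frac12\sum_{i,k}(u_i\cdot u_k)\Delta_{ik}}
\prod_{\{i,k\}\in T}\Delta_{ik}\prod_iW^i(\psi_i)\Big|_{\psi_i=\psi}.
\ee
Here $T$ runs over the trees on $\{1,\dots,s\}$, and $dP_T$ is a probability
measure on $s$-tuples of real unit vectors. The operator $\Delta_{ik}$ contracts
a field $\psi_i$ with a field $\psi_k$. The exponential produces Pfaffians. By
the Gram--Hadamard inequality these are bounded by $b_\Gamma$ per contracted
field, where $b_\Gamma^2$ is a constant times the normalized momentum sum, or the
integral, of $|\hat\Gamma|$. The constant $b_\Gamma$ can be chosen uniformly in
$\La$ for $\ell\ge1$.

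On the torus each tree line is a sum over images. We can absorb that sum by
letting the vertex at the far end of the line range over the whole plane. The
signs match because the potentials are even in each layer. So the torus
expectation is the fold of the potential given by \eqref{tree} \emph{in the
plane}, with $\Gamma$ on the tree lines and $\Gamma^\La$ in the exponential. We
call this potential $\EE^T_\La$. It includes a field independent term, counted
per unit volume.

Write $\|\cdot\|_{N,h}$ to display the parameter in \eqref{norm}. If
$h\ge16b_\Gamma$, then
\begin{align}
\|\EE^T_\La(W^1;\dots;W^s)\|_{N,h/2}&\le s!\,B^{s-1}\prod_i\|W^i\|_{N,h},
\label{tb1}\\
\|(\EE^T_\La-\EE^T)(W^1;\dots;W^s)\|_{4,h/2}&\le s!\,B^s\ell^{-4}
\prod_i\|W^i\|_{8,h}.\label{tb2}
\end{align}
To prove \eqref{tb1}, consider a vertex with $n$ legs, $d$ of which are tree
lines. Each other leg is either external or in the Pfaffian, so the vertex
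contributes at most
\[
\frac{n!}{(n-d)!}\Big(\frac h2+b_\Gamma\Big)^{n-d}\le d!\,\Big(\frac4h\Big)^dh^n .
\]
The weight $(1+\diam)^N$ of the result is at most the product of the weights of
the vertices and of the tree lines. Summing over positions, from the leaves to
the root, gives a bounded factor for each line. By Cayley's formula,
$\sum_T\prod_id_i!\le s!\,16^s$. For $s=1$ there are no lines and the constant is
$1$.

For \eqref{tb2}, interpolate linearly between $\Gamma$ and $\Gamma^\La$ in the
exponential and differentiate. This creates one more line, bounded by
\[
|\Gamma^\La(\xx)-\Gamma(\xx)|\le B\ell^{-4}(1+|\xx|)^4 .
\]
Its growth is absorbed by the extra four powers in the weights. The Gram constant
at most doubles, and the choice of the two extra legs is absorbed by the room
left in $h$. The same interpolation, now including the tree lines, shows that
$\EE^T_\La$ is Lipschitz in $\hat\Gamma$, for a $C^k$ norm of high enough order.

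For small $W$, the series $\sum_{s\ge1}(-1)^{s-1}\EE_\La^T(W;\dots;W)/s!$ thus
converges and is analytic in $W$. Its fold is
$-\log\EE_\Gamma e^{-W(\psi+\cdot)}$.

\subsection{Proof of Lemma \ref{lem:step}}\label{app:step}

Let $\cS$ be the third operation, rescaling followed by $Q$. It multiplies the
norm of a kernel with $n$ legs by at most $C^nK^{2-n/2}$, even if the input is
measured with $h/4$ in place of $h$. For large $K$, its norm is therefore at most
$CK$, and at most $C/K$ on kernels with $n\ge6$.

The bound $C/K$ also holds on irrelevant kernels with $n=2,4$. Before rescaling,
$Q$ restricts each momentum to $|p|\le4/K$, so a product of four fields has total
momentum less than $2\pi$. We may therefore replace $W_n$ by its average over
translations. Now expand the product of the $n$ smoothing kernels around $\xx_1$,
to order $k-1$, where $k=2$ for $n=2$ and $k=1$ for $n=4$. The Taylor polynomial
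integrates to zero, by irrelevance. If the points have diameter $D'$, the
weighted $L^1$ norm of the remainder is at most
\[
C\big[(D'/K)^k+(D'/K)^N\big]\le2CK^{-k}(1+D')^N .
\]
This gains the required factor $K^{-k}$. None of these constants depends on $h$.
We fix $K$ large, and then $h\ge32b_{\Gamma_j}$ for all $j$, all tori, and both
choices of symbol.

The kernel of $M$ has weighted norm at most $e^{C|z(W)|}$. Hence \eqref{wave} is
analytic from a ball for $\|\cdot\|_{N,h}$ into $\|\cdot\|_{N,h/2}$. Its linear
part is $W-z(W)\tilde U$, where $\tilde U=(\psi,mD_j\psi)$. The logarithm of the
Jacobian is $z(W)\sum_{a,\omega}\sum_pm(p)$. By Poisson summation this is
$z(W)|\La|({\rm const}+O(\ell^{-4}))$. We apply the series of Appendix
\ref{app:tree} to $W'$, with covariance $\Gamma_j$. We define $\cR_j^\La W$ by
applying $\cS$ to its field dependent part. We define $F_j^\La$ by collecting its
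constant part and the Jacobian.

Statement (a) holds by construction. Statements (b) and (c) follow from
\eqref{tb2} and the remark after it. The derivative of $\cR_j^\La$ at $0$ has
norm at most $CK$, so its Lipschitz constant on a small ball is at most $K^2$.
The operations in infinite volume commute with the symmetries. For the exchange
of layers, rescaling replaces $\bd$ by $\bd/K$. Since $K$ is odd, the $K$-th
power of the new symmetry is the original one.

The linearized map is $\cL=\cS\,\mathcal W\,(1-\tilde Uz)$, where $\mathcal W$ is
the term $s=1$ of the tree expansion, with the constant dropped. The operator
$\mathcal W$ fixes quadratic potentials and the top degree part of any
polynomial. Also $\cS$ multiplies $\nu_0$ by $K$ and preserves $g_0$. This gives
(e), for either symbol.

For the symbol $D$, $\mathcal W$ also fixes $U_g$, because $\Gamma$ is diagonal
in $a$ and $\omega$. Moreover $\cS U_\nu=KU_\nu$, $\cS U_z=U_z$ and
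$\cS U_g=U_g$. The potential $U_z-\tilde U$ is quadratic and irrelevant. In the
notation of \eqref{loc}, and modulo $U_\nu$ and $U_g$, we thus have
$\cL(zU_z+I)=z'U_z+I'$ with
\[
\|z'U_z\|_8\le C\|I\|_8,\qquad
\|I'\|_8\le\frac CK\big(\|I\|_8+\|zU_z\|_8\big).
\]
The spectral radius on the quotient is at most $C/\sqrt K\le1/4$. The Riesz
projections of $\cL$ then give (d).\qed

\subsection{Proof of Lemma \ref{lem:init}}\label{app:init}

The first part follows \cite[Sec.~II.A]{GGM}. Write
$e^{\la v_Bs_B}=\cosh(\la v_B)(1+\tanh(\la v_B)s_B)$ and expand the product.
Group the selected sets $B$ into polymers, two sets being connected when they
share a bond. Within each polymer use $s_b^2=1$. Different polymers have no bond
in common, so \eqref{grass}, applied to both layers, replaces every remaining
$s_b$ by $t+(1-t^2)E_b$.

We obtain a hard core polymer gas, with activities in the commutative algebra
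generated by the $E_b$. Give this algebra the $\ell^1$ norm with any fixed weight
per field. A polymer made of $k$ sets then has activity at most
$({\rm const}\,|\la|)^k$. For small $\la$ the Mayer series for the logarithm
converges, with an exponential weight on the size of the clusters.

Clusters of diameter less than $\ell/2$ are the same on the torus and in the
plane. The others can be lifted to the plane, covariantly under translations,
with diameter bounded by a constant times their size. Their total norm is
$O(|\la|e^{-c\ell})$. We add the term $(t-t_0)\sum_bE_b$. The result is a
potential in $\xi$ of norm $O(|\la|+|\beta-\beta_0|)$, to be integrated against
$e^{S_{t_0}}$ in each layer. Its infinite volume version has all the symmetries.

Eliminating the massive components as in Section \ref{sec2}, the covariance of
$\xi$ near $p=0$ equals $\tau(p)D_{\rm lat}(p)^{-1}\tau(-p)^T$ plus a smooth
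term. Here $\tau$ is a smooth $4\times2$ matrix. Subtract
$\chi(K^{j_0}p)\,\tau(p)D_{\rm lat}(p)^{-1}\tau(-p)^T$ from the covariance. What
is left is smooth on the whole Brillouin torus, and we integrate it out by
Appendix \ref{app:tree}.

The remaining field is $\xi=\tau\psi$, where $\psi$ has momenta
$|p|\le2K^{-j_0}$ and therefore extends to $\RR^2$. We cut off $\tau$ smoothly
outside this region, substitute, and rescale by $K^{j_0}$. Each leg costs a
bounded factor, which is compensated by starting with a larger weight per field.
This gives \eqref{sectors}, and the estimate on the volume dependence follows
from \eqref{tb2}. Finally, $\partial_\beta W(\beta_0,0)$ is obtained from
$-(1-t_0^2)\sum_bE_b$ by these substitutions. It is quadratic, and $\nu_0\ne0$
because $E_b=-\cE/t_0$ on constant $\psi$.\qed

\end{document}
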